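\documentclass[11pt]{article}
\usepackage[a4paper,total={6in,8.6in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat*{\paragraph}{\itshape}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sL}{\mathsf L}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Continuity of the phase transition\\ for planar rigidity percolation}
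\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Bernoulli bond percolation on the triangular lattice has no infinite generically rigid cluster at the rigidity threshold, with either free or wired boundary conditions. It follows that the free and wired rigidity probabilities are equal and continuous on $[0,1]$. The proof combines the quasi-crossing method of K\"ohler-Schindler and Tassion with an Imry--Ma argument for the number of degrees of freedom.
\end{abstract}

\section*{Introduction}

Consider the triangular lattice $\T$, with vertex set $V$. Under the measure $\P_p$, its edges are independently open with probability $p$, and $\omega$ is the set of open edges. In rigidity percolation, the open edges are bars and the vertices are joints. Fix a generic placement $\pi:V\to\mathbb R^2$, that is, one with algebraically independent coordinates. A field of velocities $f:V\to\mathbb R^2$ \emph{respects} a pair $uv$ if
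\begin{equation}\label{eq:bar}
\langle f(u)-f(v),\pi(u)-\pi(v)\rangle=0,
\end{equation}
and it is a \emph{motion} of a graph if it respects all of its edges. The fields $A\pi+b$ with $A$ antisymmetric are called \emph{trivial}. A finite graph is \emph{rigid} if each of its motions agrees with a trivial field on its vertices. An infinite graph is rigid if each finite subgraph lies in a finite rigid subgraph. The free and wired rigidity probabilities are
\begin{align*}
\theta^0(p)&=\P_p[\text{$0$ belongs to an infinite rigid subgraph of $\omega$}],\\
\theta^1(p)&=\P_p[\text{every finitely supported motion of $\omega$ vanishes at $0$}].
\end{align*}
A trivial field with two zeros vanishes identically, so $\theta^0\le\theta^1$. The rigidity threshold $p_r=\inf\{p:\theta^0(p)>0\}$ lies in $(0,1)$ \cite{H98}. We determine what happens at this threshold.

\begin{theorem}\label{thm:main}
We have $\theta^0(p_r)=\theta^1(p_r)=0$. The functions $\theta^0$ and $\theta^1$ are equal and continuous on $[0,1]$.
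\end{theorem}

This is deduced from a finite-size characterization of the rigid phase. Identify $V$ with $\Z^2$, and set $\Lambda_n=[-n,n]^2$ and $A_n=\Lambda_{3n}\setminus\Lambda_{2n}$. The \emph{ring event} $\cR(n)$ occurs if some rigid subgraph of $\omega$ lies in $A_n$ and contains a cycle surrounding the origin.

\begin{theorem}\label{thm:criterion}
For every $p\in[0,1]$,
\[
p>p_r\iff\theta^1(p)>0\iff\sup_n\P_p[\cR(n)]=1.
\]
\end{theorem}

\subsection*{Comments}

\paragraph{1. Non-locality.} A piece of an open path is an open path, but a large rigid graph need not contain any rigid subgraph of intermediate size. Adding one edge can therefore make a large flexible region rigid, and abrupt transitions of this kind are observed in braced square and kagome lattices \cite{ZRCM}. The main task is to exclude this mechanism. It has no counterpart for connectivity, so results on critical connectivity percolation, such as the recent preprint \cite{OAI}, do not apply.

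\paragraph{2. Boundary conditions.} Holroyd \cite{H01} proved that free and wired rigid clusters coincide for $p\ne p_r$, and left the case $p=p_r$ open. Theorem~\ref{thm:main} settles it; see Remark~\ref{rem:bc}.

\paragraph{3. Crossing probabilities.} We apply a Russo--Seymour--Welsh (RSW) theorem to unions of rigid or floppy pieces whose size is comparable to the scale of observation. These processes are symmetric and positively associated, but offer no independence at that scale and no spatial Markov property. The method of K\"ohler-Schindler and Tassion \cite{KST} was designed for this situation.

\paragraph{4. Scope.} The argument is qualitative. We obtain neither a decay rate nor a box-crossing property at $p_r$.

\subsection*{Previous works}

Generic rigidity percolation on $\T$ was studied numerically by Jacobs and Thorpe \cite{JT}, who found a continuous transition. Moukarzel, Duxbury and Leath \cite{MDL} argued instead that the density of the infinite rigid cluster jumps at the threshold, by about $0.11$ in the bond model. Recent simulations support continuity, with $p_r\approx0.6603$ \cite{JN,LSSLD}.

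The rigorous theory began with Holroyd \cite{H98}, who showed that $p_r$ lies strictly between the connectivity threshold and $1$, and that the infinite rigid cluster is unique for all but countably many $p$. H\"aggstr\"om \cite{Hag} extended uniqueness to every $p$ and studied continuity above the threshold. Boundary conditions were analysed in \cite{H01}. The new content of Theorem~\ref{thm:main} is the statement at $p_r$, which to our knowledge was open for both boundary conditions.

Several ideas below come from other works. Quasi-crossings and their construction, cascading and closing properties are due to \cite{KST}; Baldasso \cite{Bal} has used that work to exclude critical percolation in a class of dependent planar models. The number of floppy modes was interpreted as a free energy in \cite{DJTM}. Comparing a boundary effect with a perturbation of order $1/n$ is the argument of Imry and Ma \cite{IM}, made rigorous by Aizenman and Wehr \cite{AW}; see also \cite{AKN,AP}. Running this argument twice, the second time with a gain supplied by the first, follows the approach of Ding and Xia \cite{DX} to the random field Ising model. Bounding the cost of a perturbation by the number of revealed variables goes back to \cite{OS}, and we use the entropy form found in \cite{DM}.

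\subsection*{Organization of the paper}

Section~\ref{sec:background} collects the deterministic facts about rigidity, and Section~\ref{sec:sketch} outlines the argument. Section~\ref{sec:rsw} proves the RSW theorem for the symmetries of $\T$, and Section~\ref{sec:rings} applies it to build rings. Sections~\ref{sec:rare} and~\ref{sec:frequent} contain the two Imry--Ma arguments. The theorems are deduced in Section~\ref{sec:proof}.

\section{Background and notation}\label{sec:background}

We write $\P=\P_p$. Constants $c,C>0$ are absolute unless stated otherwise and may change from line to line. We use Harris' inequality, planar duality and Peierls' argument freely; see \cite{Gri,LSS}.

\paragraph{Geometry.} We draw $\T$ on $\Z^2$ with edges parallel to $(1,0)$, $(0,1)$ and $(1,1)$. Geometric notions refer to this drawing, and diameters are taken in the sup norm. The placement $\pi$ enters only through \eqref{eq:bar}. By genericity, the rigidity notions below depend only on the abstract graph, so they are preserved by all symmetries of $\T$.

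A \emph{box} is a translate of some $\Lambda_n$, and $\omega_U$ denotes the set of open edges contained in $U$. An \emph{$n$-cycle at $x$} is a cycle of $\T$, not necessarily open, that lies in $x+A_n$ and surrounds $x$. The Jordan curve theorem gives the following fact.
\begin{itemize}
\item[(T)] If the interiors of two cycles of $\T$ intersect and are not nested, then the cycles share at least two vertices. This applies to $n$-cycles at two nearest neighbours of the square grid $2n\Z^2$.
\end{itemize}

\paragraph{Rigidity.} Let $G$ be a finite set of pairs of vertices, not necessarily edges of $\T$. We write $\rk(G)$ for the rank of its constraints \eqref{eq:bar}, and $K(S)$ for the complete graph on $S$. A \emph{circuit} is a minimal set of pairs whose constraints are linearly dependent. We use two standard facts \cite{GSS}, the second being a consequence of Laman's theorem \cite{Lam}.
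\begin{itemize}
\item[(R1)] Complete graphs are rigid. Two rigid graphs sharing two vertices have a rigid union. A rigid graph with at least three vertices is $2$-connected.
\item[(R2)] Every circuit is a rigid graph.
\end{itemize}

\paragraph{Degrees of freedom.} For a finite set $S\subset V$, let
\[
\kappa(S;G)=\rk(G\cup K(S))-\rk(G).
\]
If $|S|\ge2$, the restrictions to $S$ of the motions of $G$ form a space of dimension $\kappa(S;G)+3$. The quantity $\kappa$ increases with $S$ and decreases with $G$. By submodularity of the rank and (R1),
\begin{align}
\kappa(S\cup S';G)&\le\kappa(S;G)+\kappa(S';G)&&\text{if }|S\cap S'|\ge2,\label{eq:subadd}\\
\kappa(S;G)&\ge\kappa(S';G)+\kappa(S;G^+)&&\text{if }S'\subset S,\ G\subset G^+,\ \kappa(S';G^+)=0.\label{eq:chain}
\end{align}
We also have:
\begin{itemize}
\item[(R3)] If $|S|\ge2$ and $\kappa(S;G)=0$, then $S$ lies in a rigid subgraph of $G$.
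\end{itemize}
Indeed, a pair $uv$ of $S$ is either an edge of $G$ or belongs to a circuit of $G\cup\{uv\}$, which stays rigid when $uv$ is removed. Each pair thus lies in a rigid subgraph of $G$. A motion of the union of these subgraphs is trivial on each of them, hence on $S$, hence on the union.

\paragraph{Defects.} A \emph{body} is a finite rigid subgraph of $\omega$. A \emph{floppy set} is a finite set of vertices that is connected in $\T$ and is the support of a motion of $\omega$. Both are called \emph{defects}. That a given graph is a body is an increasing event, determined by its edges. That a given set is floppy is a decreasing event, determined by the edges incident to it.

Let $\cB(\ell,\lambda)$, respectively $\cF(\ell,\lambda)$, be the event that $\Lambda_{\lambda\ell}$ contains a body, respectively a floppy set, of diameter at least $\ell$. We say that \emph{bodies are rare} if $\P[\cB(\ell,\lambda)]\to0$ as $\ell\to\infty$, for every $\lambda$. We define \emph{floppy sets are rare} in the same way.

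\paragraph{Pinned vertices.} Fix a box $U$. A vertex is \emph{pinned in $U$} if every motion of $\omega$ supported in $U$ vanishes there. The set $\sL$ of the other vertices is the support of a generic such motion. Its components in $\T$ are therefore floppy sets, and it contains every floppy set lying in $U$.

\begin{lemma}\label{lem:loose}
\begin{itemize}
\item[(i)] A vertex surrounded by a cycle of $\T$ with all its vertices in $\sL$ belongs to $\sL$.
\item[(ii)] Suppose that a field $g$ vanishes outside $U$ and respects every open edge with no endpoint in $\sL$. Then $g$ can be modified on $\sL$ to become a motion of $\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U^+$ be a box containing all neighbours of the vertices of $U$.

(i) Let $Z=V\cap(U^+\setminus U)$ and $G=\omega_{U^+}\cup K(Z)$. If $v\in U$ is pinned, then $\kappa(Z\cup\{v\};G)=0$, so $Z\cup\{v\}$ lies in a rigid subgraph of $G$. This subgraph is connected, and every motion of $\omega$ supported in $U$ vanishes on it. Hence a path of $\T$ made of pinned vertices leads from $v$ out of $U$.

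(ii) Now let $Z=(V\cap U^+)\setminus\sL$, and let $F$ be the set of open edges incident to $\sL$. A motion with support $\sL$ respects $F\cup K(Z)$. By (R2), it vanishes on every circuit of $F\cup K(Z)$ that contains a pair of $Z$. Such a circuit thus contains no edge of $F$, and so $\rk(F\cup K(Z))=\rk(F)+\rk(K(Z))$. Consequently there is a field $f$ that respects $F$ and is such that $f-g$ respects $K(Z)$. After subtracting a trivial field from $f$, we have $f=g$ on $Z$. Replace $g$ by $f$ on $\sL$.
\end{proof}

A \emph{link} is a pair of distinct vertices that are adjacent in $\T$ or belong to a common defect. We draw it as the edge between them or as a lattice path in the defect. A \emph{chain} is a sequence of consecutive links. It \emph{lies in} a set if all the edges and defects that it uses do.

\begin{lemma}\label{lem:cut}
Let $S$ be a set of vertices pinned in $U$.
\begin{itemize}
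\item[(i)] Let $\Gamma\subset U$ be a cycle of $\T$ surrounding $S$. If $G$ contains all open edges with an endpoint in the interior of $\Gamma$, then $\kappa(S;G)\le\kappa(\Gamma;G)$.
\item[(ii)] If a closed chain of $k$ links lies in $U$ and has non-zero winding number around every vertex of $S$, then $\kappa(S;\omega_U)\le2k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take a motion of $G$ that vanishes on $\Gamma$, and set it to zero outside $\Gamma$. The result is a motion of $\omega$ supported in $U$, so it vanishes on $S$. Thus the values of a motion of $G$ on $\Gamma$ determine its values on $S$.

(ii) It suffices to show that a motion $f$ of $\omega_U$ that vanishes at the endpoints of the links vanishes on $S$. Such an $f$ is zero on each body used by the chain. So every vertex of the drawn chain is a zero of $f$ or belongs to $\sL$. Let $g=f$ at the vertices off the chain with non-zero winding number, and $g=0$ elsewhere. Lemma~\ref{lem:loose}(ii) applies to $g$. Since $S$ is pinned, $f=g=0$ on $S$.
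\end{proof}

\section{Sketch of proof}\label{sec:sketch}

Assume that $\theta^1(p)>0$. We must produce rings with probability close to $1$. There are three steps.

First, floppy sets are rare. Otherwise the RSW theorem would join them into cycles around the origin at infinitely many scales, and the origin would move.

Second, bodies are not rare. By Lemma~\ref{lem:cut}, the pinned part of a box of size $n$ has $O(n)$ degrees of freedom. Sprinkling small rings with density $K/n$ changes the law only boundedly, and removes about $Kn$ degrees of freedom if there are no large defects. This is a contradiction for large $K$. The difficulty is that the probabilities $u_j$ of defects at the successive scales may tend to zero without being summable, so that the defects cover almost the whole plane. But defects also serve as shortcuts for chains. We show that scale $j$ destroys a fraction $O(u_j^{9/10})$ of the useful area, while a chain that bends to visit the defects saves a fraction at least $cu_j^{3/4}$ of its length. The second effect dominates.

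Third, bodies are very likely at some scale. By the second step and the RSW theorem, rings have probability bounded below at arbitrarily large scales $m$. Sprinkling rings of size $m$ shows that the same holds over any prescribed number of scales above $m$. These larger rings enclose most of the plane, and there is no need to sprinkle inside a ring. The sprinkling can then be repeated with a negligible change of the law, and it yields a large body with probability close to $1$. The RSW theorem turns this body into a ring.

\section{Quasi-crossings on the triangular lattice}\label{sec:rsw}

Let $\cX$ be a random subgraph of $\T$ or of its dual $\T^\star$. Assume that its law is positively associated and invariant under the symmetries of $\T$. Let $\cP(n,\lambda)$ be the event that $\cX$ contains a path in $\Lambda_{\lambda n}$ of diameter at least $n/\lambda$. Let $\cO(n)$ be the event that it contains a cycle in $\Lambda_{8n/3}\setminus\Lambda_{7n/3}$ surrounding the origin.

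\begin{proposition}\label{prop:rsw}
For all $\varepsilon>0$ and $\lambda\ge1$ there are $\delta>0$ and $n_*$ such that, for every such $\cX$ and every $n\ge n_*$,
\begin{itemize}
\item[(i)] if $\P[\cP(n,\lambda)]\ge\varepsilon$, then $\P[\cO(n)]\ge\delta$;
\item[(ii)] if $\P[\cP(n,\lambda)]\ge1-\delta$, then $\P[\cO(n)]\ge1-\varepsilon$.
\end{itemize}
\end{proposition}

The theorem of \cite{KST} is stated for the symmetries of the square lattice, with a remark that the method extends to other lattices. We carry out the extension here. The scheme is theirs. Having no quarter turn, we let the aspect ratio of the rectangles depend on the scale.

\subsection{Gluing constructions}

Until the end of the proof of \eqref{eq:rsw}, we draw $\T$ with equilateral faces and horizontal edges of length $1$, and then contract the vertical axis by $\sqrt3$. The law of $\cX$ is now invariant under the translations of $\Z^2$, the reflections in both axes, and a linear map $\varrho$ of order $6$. A path is a simple polygonal curve, called open if it is contained in $\cX$.

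Let $R(w,h)=[-w,w]\times[-h,h]$, and let $\cH(w,h)$ and $\cV(w,h)$ be the events that an open path crosses this rectangle horizontally and vertically. Set
\[
a(n)=\tfrac12\,\P[R(n,n)\text{ is connected to }\partial R(10n,10n)],\qquad b(n)=\P[\cH(100n,n)].
\]
We write $x\succeq y$ if $x\ge cy^C$.

A path from $R(n,n)$ to $\partial R(10n,10n)$ has an image under a power of $\varrho$ that lies in $R(20n,20n)$ and has vertical extent at least $4n$. By a union bound,
\begin{equation}\label{eq:short}
\P[\cV(20n,n)]\ge c\,a(n).
\end{equation}
The image under $\varrho$ of a horizontal crossing of $R(100n,n)$ crosses $R(10n,n)$ vertically, so it can join two overlapping horizontal crossings. Also, the images under $\varrho^{\pm1}$ of a thin vertical rectangle have directions $(\pm3,1)$, and their translates can be arranged in a zigzag along a horizontal strip. Positive association therefore gives, for a small absolute rational $\tau>0$ and all large $n$,
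\begin{equation}\label{eq:glue}
\P[\cH(\lambda n,n)]\ge b(n)^{C(\lambda)},\qquad b(n)\succeq\P[\cV(6\tau n,n)].
\end{equation}

Fix $I$ with $(3/4)^I\le\tau/200$ and put $\beta=\beta(n)=\tau(3/4)^In/100$. Fix an integer $M$ with $21n/M\le\beta(n)$ and put $s=s(n)=\beta(n)/(10M)$. We only use the scales $n=n_k=n_0M^k$. Here $n_0$ is a large absolute integer, chosen so that all translation lengths below are integers.

Given a horizontal strip of height at most $2n$ whose boundary lines have integer ordinates, let $\cU$ be the following event: some open path in the strip stays in $\{|x|\le30n\}$ and starts on a boundary line, at horizontal distance at least $s$ from the midpoint of its horizontal projection.

\begin{lemma}\label{lem:offcentre}
For every such strip, $b(n)\succeq\P[\cU]$.
\end{lemma}

\begin{proof}
At the cost of a factor $4$, assume that the path starts on the lower line, to the right of the midpoint $o$ of its projection $[l,r]$. There are multiples $z,t$ of $s/4$ with $o+s/4\le z\le o+s/2$ and $r-z\le t\le z-l$. By a union bound we may fix them. Thus, with probability at least $c\,\P[\cU]$, the part $\{|x-z|\le t\}$ of the strip contains an open path from its left side to a bottom point with $x\ge z+s/2$.

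This path meets any path realizing the mirror event. Together they give an open arch in the strip whose base contains $[z-s/2,z+s/2]$. Intersect boundedly many translates of the arch event by consecutive multiples of $s/2$. Two arches with overlapping, non-nested bases meet. So the arches with maximal bases form a connected set, and it crosses a translate of $R(100n,n)$.
\end{proof}

\begin{lemma}\label{lem:frame}
Either $b(n)\succeq a(n)$, or there are integers $h\in[(3/4)^In,n]$ and $w\in[99\beta,20n]$ such that each of the events
\begin{equation}\label{eq:frame}
\cV(w+2\beta,h),\qquad\cH(w-\beta,h),\qquad\cV(w-50\beta,3h/4)
\end{equation}
has probability at least $c\,a(n)$. In the second case,
\begin{equation}\label{eq:wide}
b(n)\succeq a(n)\,\P[\cH(w+16\beta,h)].
\end{equation}
\end{lemma}

\begin{proof}
Put $h_i=(3/4)^in$ for $0\le i\le I$. Given a vertical crossing of $[-20n,20n]\times[0,2n]$, let $\gamma_i$ be its portion from the bottom until it first reaches height $2h_i$, and let $2w_i$ be the width of $\gamma_i$. Since $\sum h_i\le4n$, one of the following holds:
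\[
w_0\le5\tau n,\qquad w_I\ge\tau n,\qquad w_{i+1}\le w_i-\tau h_i\ \text{ for some }i<I.
\]
By \eqref{eq:short}, a crossing of one of these types exists with probability at least $c\,a(n)$. The first type gives one of boundedly many translates of $\cV(6\tau n,n)$, and the second gives one of boundedly many translates of $\cH(100h_I,h_I)$. In both cases \eqref{eq:glue} yields $b(n)\succeq a(n)$.

For the third type, use a union bound to fix $i$, the multiple $w$ of $\beta$ with $w\le w_i<w+\beta$, and the horizontal positions of $\gamma_i$ and $\gamma_{i+1}$ up to $\beta/2$. As $\tau h_i\ge100\beta$, this gives \eqref{eq:frame} with $h=h_i$. To get \eqref{eq:wide}, translate $\cH(w+16\beta,h)$ by consecutive multiples of $\beta$ and join the crossings by translates of $\cV(w+2\beta,h)$.
\end{proof}

\subsection{Construction and cascading}

Let $\alpha_k=a(n_k)\le1/2$. Covering a square by smaller ones shows that $\alpha_k\ge c\,\alpha_{k+1}$, and hence $\alpha_k\ge\alpha_{k+1}^C$. Let $N$ be a large absolute constant, and call the level $k$ \emph{poor} if $b(n_k)<\alpha_{k+1}^N$. The other constants of this subsection do not depend on $N$.

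For $N$ large, a poor level falls under the second case of Lemma~\ref{lem:frame}, and we denote its parameters by $w_k,h_k,\beta_k$. By Lemma~\ref{lem:offcentre} and \eqref{eq:wide}, a poor level satisfies
\begin{equation}\label{eq:tiny}
\P[\cU]+\P[\cH(w_k+16\beta_k,h_k)]\le\alpha_{k+1}^{N/C}
\end{equation}
for each strip at scale $n_k$.

For a poor level $k$, a \emph{$k$-path} is a path in $R_k=R(w_k+3\beta_k,h_k)$ joining the two targets $[-\beta_k,\beta_k]\times\{\pm h_k\}$. For poor levels $j<k$, the \emph{quasi-crossing} $\cQ(k,j)$ occurs if each vertical side of $S_k=R(w_k+20\beta_k,h_k)$ is connected within $S_k$ to some open $j$-path. Its probability is denoted by $q(k,j)$. Note that $R_j\subset R(\beta_k,\beta_k)$.

We recall the corridor lemma of \cite{KST}. \emph{Let $S\supset R_j$ be a rectangle. Let $W,W'\subset S$ be connected finite unions of paths, each containing a $j$-path, that touch two opposite sides of $S$ respectively. Then a path $\gamma$ in $S$ joining the other two sides contains a $j$-path or meets $W\cup W'$.} Indeed, if $\gamma$ contains no $j$-path, then some curve in $R_j\setminus\gamma$ separates the two targets in $R_j$. This curve joins $W$ to $W'$, and $\gamma$ must meet the union of the three sets.

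\begin{lemma}\label{lem:cascade}
There is $C_1$ such that, for $N$ large, $q(k,j)\ge\frac12\alpha_k^{C_1}$ whenever $j<k$ and the levels $j,\dots,k$ are all poor.
\end{lemma}

\begin{proof}
We first show that $q(k,k-1)\ge\alpha_k^{C_1}$ if $k-1$ and $k$ are poor. Drop the index $k$ and mark the parameters of level $k-1$ by a prime, so that $\beta'=10s$.

Outside $\cU$, both endpoints of a vertical crossing are within horizontal distance $s$ of the midpoint of its projection. So \eqref{eq:frame}, \eqref{eq:tiny} and a union bound over positions show that each of the following exists with probability at least $c\,\alpha_k$:
\begin{itemize}
\item an open $(k-1)$-path with endpoints within $2s'$ of the line $x=5s$, and likewise for the line $x=-5s$;
\item an open vertical crossing of $[-w+49\beta,w-49\beta]\times[-h',h]$ with endpoints within $2s$ of the line $x=0$, and likewise with $[-h,h']$ in place of $[-h',h]$.
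\end{itemize}
Suppose that all four paths exist. Each of the two long ones starts between the two short ones. It either hits one of them, or stays between them across $R_{k-1}$ and so contains a $(k-1)$-path. We obtain sets $W,W'$ as in the corridor lemma, touching the top and the bottom of $R(w-49\beta,h)$.

Add the two translates of $\cH(w-\beta,h)$ by $(\pm21\beta,0)$. Each of these crossings traverses $R(w-49\beta,h)$, so it is connected to an open $(k-1)$-path. They reach the right and the left side of $S_k$ respectively, so $\cQ(k,k-1)$ occurs. Positive association gives the claimed bound.

We now proceed by induction on $k$. Let $j,\dots,k+1$ be poor, with $j<k$. Let $\cE$ be the increasing event that some open $k$-path contains no $j$-path. Then $\cQ(k+1,k)\subset\cQ(k+1,j)\cup\cE$.

On $\cE\cap\cQ(k,j)$, the corridor lemma provides an open path in $S_k$ from the lower target of $R_k$ to a vertical side of $S_k$. Unless $\cU$ occurs, the midpoint of its projection is within $2\beta_k$ of $0$, and then $\cH(w_k+16\beta_k,h_k)$ occurs. By positive association and \eqref{eq:tiny}, $\P[\cE]\,q(k,j)\le\alpha_{k+1}^{N/C}$. Therefore
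\[
q(k+1,j)\ge\alpha_{k+1}^{C_1}-2\alpha_{k+1}^{N/C}\alpha_k^{-C_1}\ge\tfrac12\alpha_{k+1}^{C_1}
\]
when $N$ is large.
\end{proof}

\subsection{Closing}

Fix $N$ as in Lemma~\ref{lem:cascade}, and so large that level $0$ is not poor. This is possible because all edges have the same probability $p_0$ of being open, with $b(n_0)\ge p_0^C$ and $\alpha_1\le Cp_0$. We claim that for every $k$,
\begin{equation}\label{eq:rsw}
b(n_k)\succeq\alpha_{k+1}.
\end{equation}
We may assume that $k$ is poor. Let $j-1$ be the last level below $k$ that is not poor, so that $b(n_{j-1})\ge\alpha_j^N$. If $j=k$, then \eqref{eq:glue} gives the claim.

If $j<k$, then $q(k,j)\succeq\alpha_k$. On $\cQ(k,j)$, the rectangle $R_j$ is connected to the boundary of $S_k$, so $\alpha_j\ge c\,q(k,j)\succeq\alpha_k$. By \eqref{eq:glue}, $R_j$ is crossed horizontally with probability $\succeq b(n_{j-1})\succeq\alpha_k$. Such a crossing meets every $j$-path, so together with $\cQ(k,j)$ it gives a horizontal crossing of $S_k$. Now \eqref{eq:wide} proves \eqref{eq:rsw}.

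\begin{proof}[Proof of Proposition~\ref{prop:rsw}]
(i) Let $k$ be maximal with $n_{k+1}\le n/(1000\lambda)$. A union bound gives $\alpha_{k+1}\ge c(\lambda)\varepsilon$, so $b(n_k)$ is bounded below by \eqref{eq:rsw}. The sides of $\Lambda_n$ are parallel to edges of $\T$. Hence four long crossings, obtained from \eqref{eq:glue} by rotation and translation, produce $\cO(n)$.

(ii) The dual configuration $\cX^\star$ satisfies the same hypotheses as $\cX$. Suppose that $\P[\cO(n)]<1-\varepsilon$. Then $\cX^\star$ has a path in $\Lambda_{4n}$ of diameter at least $n/4$ with probability at least $\varepsilon$. Apply (i) to $\cX^\star$ at scale $n'=\lfloor n/(20\lambda)\rfloor$. By positive association, with probability at least some $\delta'(\varepsilon,\lambda)>0$, every point $x\in n'\Z^2\cap\Lambda_{2\lambda n}$ is surrounded by a cycle of $\cX^\star$ in $x+A_{n'}$. This excludes $\cP(n,\lambda)$, so any $\delta<\delta'$ works.
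\end{proof}

\section{From defects to rings}\label{sec:rings}

\subsection{Two applications of the RSW theorem}

\begin{lemma}\label{lem:floppy}
If $\theta^1(p)>0$, then floppy sets are rare.
\end{lemma}

\begin{proof}
Suppose that $\P[\cF(\ell,\lambda)]\ge\varepsilon$ for arbitrarily large $\ell$. Let $\cX$ be the subgraph of $\T$ induced by the union of the floppy sets that have diameter at most $4\lambda\ell$ for the graph distance of $\T$. Its law is invariant, and it is positively associated by Harris' inequality. By Proposition~\ref{prop:rsw}(i), $\P[\cO(n)]\ge\delta$ for $n=\lceil100\lambda\ell\rceil$, with $\delta$ independent of $\ell$.

This event depends only on the edges in $A_n$. Along a sparse sequence of scales the events are thus independent, and almost surely one of them occurs. By Lemma~\ref{lem:loose}(i), the origin is then not pinned in a large enough box. So $\theta^1(p)=0$.
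\end{proof}

\begin{lemma}\label{lem:ring}
For all $\varepsilon>0$ and $\lambda\ge1$ there is $\delta>0$ such that, for all large $\ell$ and all integers $n\in[100\lambda\ell,1000\lambda\ell]$,
\begin{align*}
\P[\cB(\ell,\lambda)]\ge\varepsilon&\implies\P[\cR(n)]\ge\delta,\\
\P[\cB(\ell,\lambda)]\ge1-\delta&\implies\P[\cR(n)]\ge1-\varepsilon.
\end{align*}
\end{lemma}

\begin{proof}
Consider the bodies of diameter at most $4\lambda\ell$ for the graph distance of $\T$, and call the interiors of their cycles \emph{discs}. Let $\cX$ consist of the edges of $\T^\star$ that are contained in a disc. It is invariant and positively associated. On $\cB(\ell,\lambda)$, the large body is $2$-connected, so its outer boundary is a cycle. The faces inside this cycle give a path of $\cX$ in $\Lambda_{\lambda\ell}$ of diameter at least $\ell/2$. By Proposition~\ref{prop:rsw}, it remains to check that $\cO(n)\subset\cR(n)$.

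Cover a cycle realizing $\cO(n)$ by discs that meet it and are maximal under inclusion. Their intersection graph is connected. By (T) and (R1), the corresponding bodies have a rigid union, and this union lies in $A_n$. A curve from the origin to infinity enters one of the discs, and so meets the union. Hence the union contains a cycle surrounding the origin.
\end{proof}

\subsection{Sprinkling rings}\label{sec:sprinkle}

Fix an integer $m\ge10$ and a number $\rho$ with $0<\rho\le\P[\cR(2m)]$. A \emph{cell} is a square $x+[-7m,7m)^2$ with $x\in14m\Z^2$, and we label it by $x$. An edge belongs to the cell containing its midpoint. The increasing event $x+\cR(2m)$ depends only on the cell $x$. By Harris' inequality and Strassen's theorem, we can couple $\omega$, independently in each cell $x$, with a configuration $\hat\omega\supset\omega$ that has the law of $\omega$ conditioned on $x+\cR(2m)$.

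Let $(\xi_x)$ be independent Bernoulli variables of parameter $\eta$, independent of $(\omega,\hat\omega)$. To \emph{sprinkle} a set $D$ of cells at rate $\eta$, we visit them in a fixed order and \emph{upgrade} those with $\xi_x=1$, by replacing $\omega$ with $\hat\omega$ there. The final configuration is denoted by $\omega'$.

In one cell, the new law has a density with respect to the old one whose second moment is at most $1+\eta^2/\rho$. Its relative entropy is thus at most $\eta^2/\rho$. If an event $\cE$ depends on at most $r$ cells of $D$, the inequalities of Pinsker and Cauchy--Schwarz give
\begin{equation}\label{eq:change}
\big|\P[\omega'\in\cE]-\P[\cE]\big|\le\sqrt{r\eta^2/\rho},\qquad\P[\omega'\in\cE]^2\le e^{r\eta^2/\rho}\,\P[\cE].
\end{equation}

Let $U$ be a box containing the cells of $D$, and let $S$ be the set of vertices of these cells that are pinned in $U$ for $\omega$. For $x\in D$, let $\Gamma_x$ be an $m$-cycle at $x$ with vertices in $S$, chosen as a function of $\omega$, if there is one. By planar duality for sites,
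\begin{equation}\label{eq:exists}
\text{$\Gamma_x$ exists if no floppy set in $U$ of diameter at least $m/2$ meets the cell $x$.}
\end{equation}
Let $G_x$ be the configuration in $U$ just before the visit of $x$. Upgrading $x$ creates a body with a cycle around $\Gamma_x$. After that, $\Gamma_x$ has no degree of freedom, by Lemma~\ref{lem:cut}(i). Repeated use of \eqref{eq:chain} gives
\begin{equation}\label{eq:consume}
\kappa(S;\omega_U)\ge\sum_{x\text{ upgraded}}\kappa(\Gamma_x;G_x),
\end{equation}
where a term is read as $0$ if $\Gamma_x$ does not exist.

\section{Defects cannot all be rare}\label{sec:rare}

\begin{proposition}\label{prop:rare}
If $p>0$, then bodies and floppy sets are not both rare.
\end{proposition}

Throughout this section we assume that both are rare. Let $\Delta>1000$ be a large absolute odd integer, and put $L_j=14m\Delta^j$ for $j\ge-1$. For $j\ge0$, a \emph{$j$-square} is a translate of $[-L_j/2,L_j/2)^2$ by a point of $L_j\Z^2$, and a defect has \emph{level $j$} if its diameter lies in $[L_{j-1},L_j)$. The $0$-squares are the cells.

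Let $u_j$ be the probability that a defect of level $j$ meets a given $j$-square. Our assumption implies that $u_j\to0$, and that $u_*=\sup_ju_j$ can be made as small as we wish by fixing $m$ large. For large $J$, put
\[
n=L_J,\qquad U=\Lambda_{300n},\qquad\Sigma_J=\sum_{j=0}^Ju_j^{9/10},
\]
and let $S$ be the set of vertices of the central $J$-square that are pinned in $U$. Lemmas~\ref{lem:area} and~\ref{lem:length} below contradict each other, which proves the proposition.

\subsection{Lower bound on the degrees of freedom}

\begin{lemma}\label{lem:area}
For $m$ large, $n^{-1}e^{4\Sigma_J}\,\E[\kappa(S;\omega_U)]\to\infty$ as $J\to\infty$.
\end{lemma}

\begin{proof}
Fix $K$, and note that $\rho=\P[\cR(2m)]>0$. Sprinkle all cells of the plane at rate $\eta=K\Delta^{-J}$, starting with those of the central $J$-square. An \emph{obstacle} is a floppy set of $\omega$ or a body of $\omega'$. Define $u'_j$ like $u_j$, with obstacles in place of defects. The event in question depends only on a $5\times5$ array of $j$-squares. By \eqref{eq:change}, for $j\le J+1$,
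\[
u_j'\le2u_j+C'\min\{\Delta^{j-J},\sqrt{u_j}\},
\]
where $C'$ depends on $K$ and $\rho$ but not on $J$. Since $u_j\to0$, we get, as $J\to\infty$,
\begin{equation}\label{eq:uprime}
\sum_{j\le J+1}(u_j')^{9/10}\le2\Sigma_J+o(1),\qquad\max_{j\le J+1}u_j'\le2u_*+o(1).
\end{equation}
We may thus assume that $(u'_j)^{9/10}\le1/6$ for all $j\le J+1$.

In a given $j$-square, let $N_j$ count the cells with the following property: for every $i\le j$, the $i$-square containing the cell meets no obstacle of level $i$. We show by induction on $j\le J+1$ that
\begin{equation}\label{eq:moments}
\|N_j\|_{10}\le2\,\E N_j,\qquad\E N_j\ge\Delta^{2j}\exp\Big(-2\sum_{i\le j}(u_i')^{9/10}\Big).
\end{equation}
This is clear for $j=0$. For $j\ge1$, let $Y$ be the sum of the $\Delta^2$ variables $N_{j-1}$ attached to the subsquares. They split into $25$ families, each consisting of independent variables. The Marcinkiewicz--Zygmund inequality and the induction hypothesis give
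\[
\|Y-\E Y\|_{10}\le C\Delta\|N_{j-1}\|_{10}\le\tfrac12\E Y,
\]
provided that $\Delta\ge4C$. This fixes $\Delta$. We have $0\le N_j\le Y$, with $N_j=Y$ outside an event of probability $u_j'$. By H\"older's inequality,
\[
\E N_j\ge\big(1-\tfrac32(u_j')^{9/10}\big)\E Y\ge\tfrac34\E Y,
\]
and both parts of \eqref{eq:moments} follow.

Call a cell \emph{clear} if it meets no obstacle of level $0,\dots,J+1$. By stationarity, \eqref{eq:uprime} and \eqref{eq:moments}, each cell is clear with probability at least $\frac12e^{-4\Sigma_J}$ when $J$ is large. Every obstacle in $U$ of diameter at least $m/2$ has one of these levels. So for a clear cell $x$ of the central $J$-square, $\Gamma_x$ exists by \eqref{eq:exists}, and $\kappa(\Gamma_x;G_x)\ge\kappa(\Gamma_x;\omega'_U)\ge1$ by (R3). Since $\xi_x$ is independent of $(\Gamma_x,G_x)$, \eqref{eq:consume} yields
\[
\E[\kappa(S;\omega_U)]\ge\eta\,\Delta^{2J}\cdot\tfrac12e^{-4\Sigma_J}=\frac K{28m}\,n\,e^{-4\Sigma_J}.
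\]
As $K$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Upper bound on the degrees of freedom}

\begin{lemma}\label{lem:length}
For $m$ large and all large $J$, $\E[\kappa(S;\omega_U)]\le Cn\,e^{-4\Sigma_J}$.
\end{lemma}

\begin{proof}
Let $|\cdot|$ be the Euclidean norm. Given an integer $T\ge L_0$ and vertices $x,y$ with $T/4\le|x-y|\le T$, let $d_T(x,y)$ be the least number of links in a chain from $x$ to $y$ lying within distance $10T$ of $x$. For a vertex $v$, let $X_T(v)$ be the maximum of $d_T(x,y)/|x-y|$ over such pairs with $|x-v|\le5T$. We call $(T,\mu)$ \emph{attainable} if
\[
\E\exp(X_T(0)/\mu)\le e.
\]
Using only edges of $\T$, we see that $(L_0,2)$ is attainable.

\paragraph{Averaging.} Let $(T,\mu)$ be attainable, let $T'=QT$ be an integer with $Q$ larger than an absolute constant, and put $\nu=(1+6/T)\mu$. Consider vertices $x,y$ within $7T'$ of the origin such that $T'/20\le|x-y|\le T'$. Let $Z\ge1$ be the least number such that every such pair is joined by a chain of at most $Z\nu|x-y|$ links lying within $T'$ of the segment $[x,y]$.

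Cut $[x,y]$ into $r=\lceil2|x-y|/T\rceil\ge Q/10$ equal pieces and round the division points to $\Z^2$. Let $\bar x,\bar y$ be points of $T\Z^2$ nearest to $x,y$, and let $v_i$ be a vertex nearest to $\bar x+\frac ir(\bar y-\bar x)$. Concatenating optimal chains for the pieces gives a chain with at most
\[
(1+6/T)\,|x-y|\cdot\frac1r\sum_{i<r}X_T(v_i)
\]
links. The variables $X_T(v_i)$ split into boundedly many families, each consisting of independent variables. By the inequalities of H\"older and Markov, their average exceeds $(1+t)\mu$ with probability at most $e^{-ctr}$. There are at most $CQ^5$ triples $(\bar x,\bar y,r)$, so $\P[Z>1+t]\le CQ^5e^{-ctQ}$. For $Q$ large this implies
\begin{equation}\label{eq:Z}
\E e^Z\le e^{1+Q^{-1/2}},\qquad\E e^{4Z}\le C.
\end{equation}
Since $X_{T'}(0)\le Z\nu$, the pair $(T',2\nu)$ is attainable.

\paragraph{Using the defects of one level.} Suppose in addition that, for some $j$ with $u_j>0$,
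\[
T'=M_jL_j,\qquad M_j=\lceil u_j^{-3/4}\rceil,\qquad Q\ge M_j^4,\qquad\mu\ge2^{-j}.
\]
We claim that, if $m$ is large,
\begin{equation}\label{eq:gain}
\big(T',(1-c/M_j)\nu\big)\text{ is attainable}.
\end{equation}
Write $M=M_j$ and $L=L_j$. By the rotational symmetry of $\T$, the following holds for every vertex $v$ and unit vector $\mathbf e$. With probability at least $u_j/6$, some defect lying within $CL$ of $v$ contains vertices $x_1,y_1$ with $\langle y_1-x_1,\mathbf e\rangle\ge c_1L$. Here $c_1$ depends only on $\Delta$, so it is absolute.

Take a pair $x,y$ from the definition of $X_{T'}(0)$, and let $\mathbf e$ be the direction of $y-x$. Consider the rectangle of width $c_2\sqrt M\,L$ along the middle quarter of $[x,y]$, where $c_2$ is a small constant. It contains $cM^{3/2}$ vertices $v$ for which the above events are independent. All these events fail with probability at most
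\[
\exp(-c\,u_jM^{3/2})\le\exp(-cM^{1/6}).
\]
If one of them occurs, then $|x-x_1|$ and $|y_1-y|$ exceed the lengths of their projections on $[x,y]$ by at most $Cc_2^2L$. For $c_2$ small we get
\begin{equation}\label{eq:detour}
|x-x_1|+|y_1-y|\le|x-y|-c_1L/2.
\end{equation}
Moving $x$ and $y$ by $O(L)$ shifts the segment by $O(L)$ and turns it by $O(1/M)$, so the same defect still gives \eqref{eq:detour}. It is thus enough to treat the $O(M^4)$ relevant pairs of points of $L\Z^2$. Hence there is an event $\cS$ with $\P[\cS^c]\le CM^4\exp(-cM^{1/6})$ on which every pair $x,y$ has such a defect.

On $\cS$, join $x$ to $x_1$ and $y_1$ to $y$ by the chains from the definition of $Z$, and $x_1$ to $y_1$ by one link. Since $\nu L\ge14m$, this last link costs at most $Z\nu c_1L/4$. Therefore $X_{T'}(0)\le(1-g)Z\nu$ on $\cS$, where $g=c_1/(4M)$. By \eqref{eq:Z} and the inequalities of Jensen and Cauchy--Schwarz,
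\[
\E\exp\Big(\frac{X_{T'}(0)}{(1-g/2)\nu}\Big)\le e^{(1-g/2)(1+M^{-2})}+C\,\P[\cS^c]^{1/2}.
\]
The right-hand side is at most $e$ when $M$ is large, which holds if $u_*$ is small. This proves \eqref{eq:gain}.

\paragraph{Choice of levels.} For $j\le J$ with $u_j>0$, let $I_j=[L_ju_j^3,L_ju_j^{-3}]$. If $I_j\not\subset[L_0,L_J]$, then $u_j^3\le\max\{\Delta^{-j},\Delta^{j-J}\}$. Such levels contribute at most $C$ to $\Sigma_J$. Go through the other levels in decreasing order of $u_j$, and select a level if its interval is disjoint from those already selected.

If $j$ is rejected, then $I_j$ meets some selected $I_i$ with $u_i\ge u_j$. In that case $\Delta^{|i-j|}\le u_j^{-6}$, and so $u_j^{9/10}\le u_i^{4/5}\Delta^{-|i-j|/60}$. Summing over $j$, we obtain
\begin{equation}\label{eq:vitali}
\Sigma_J\le C+C\,u_*^{1/20}\sum_{i\text{ selected}}u_i^{3/4}.
\end{equation}

Start from $(L_0,2)$ and apply \eqref{eq:gain} at the selected levels in increasing order. The condition $Q\ge M_j^4$ holds because the intervals are disjoint and lie in $[L_0,L_J]$. The condition $\mu\ge2^{-j}$ holds because each step at most halves $\mu$. Finish with one averaging step to reach $T'=n$. The successive values of $T$ grow at least geometrically, so the factors $1+6/T$ have a bounded product. Thus $(n,\mu)$ is attainable for some
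\[
\mu\le C\exp\Big(-c\sum_{i\text{ selected}}u_i^{3/4}\Big)\le Ce^{-4\Sigma_J},
\]
where the second inequality follows from \eqref{eq:vitali} when $u_*$ is small.

By Jensen's inequality, $\E X_n(0)\le\mu$. Approximate the circle of radius $100n$ by a lattice polygon with sides of length between $n/4$ and $n$, and replace each side by an optimal chain. The resulting closed chain lies in $U$, winds once around $\Lambda_n$, and has at most $Cn\mu$ links on average. Lemma~\ref{lem:cut}(ii) completes the proof.
\end{proof}

\section{From positive to high probability}\label{sec:frequent}

\begin{proposition}\label{prop:frequent}
If floppy sets are rare and bodies are not, then $\limsup_{\ell\to\infty}\P[\cB(\ell,9)]=1$.
\end{proposition}

By Lemma~\ref{lem:ring}, there is $\rho>0$ such that $\P[\cR(2m)]\ge\rho$ for infinitely many $m$. In this section $m$ is always one of these values, and it is taken large after all other parameters have been fixed. Put $\sigma_i=14m\cdot7^i$. Given $J\ge0$, let $k=7^J$ and $\ell=\sigma_J$.

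\subsection{Local weights}

For $x\in2m\Z^2$, define the window $W_x=x+\Lambda_{2\ell}$ and the weight
\[
z_x(\omega)=\min\{\kappa(\Gamma;\omega_{W_x}):\Gamma\text{ is an $m$-cycle at }x\}.
\]
The weights are stationary, bounded, and decreasing in $\omega$.

A \emph{block} is a translate of $[-\ell/2,\ell/2)^2$ by a point of $\ell\Z^2$. It consists of $k^2$ cells and contains $7k\times7k$ points of $2m\Z^2$. These points split into $49$ classes modulo $14m$. Each class is a translate of the set of cell centres of the block. For a class $D$, let
\[
\cE_t(D)=\Big\{\sum_{x\in D}\min(z_x,t)\ge kt/14\Big\}.
\]
This is a decreasing event. Its probability $e(t)$ does not depend on $D$, and vanishes for large $t$. A block is \emph{$t$-cheap} if $\cE_t(D)$ fails for each of its classes. A \emph{loop} is a cyclic sequence of blocks in which consecutive blocks share a side.

\begin{lemma}\label{lem:cheap}
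\begin{itemize}
\item[(i)] Suppose that a loop of $r$ blocks, all $t$-cheap, surrounds a box and stays at distance at least $\ell$ from it. Let $U$ be a box containing the windows of all points of these blocks. Then every set $S$ of vertices of the inner box that are pinned in $U$ satisfies $\kappa(S;\omega_U)\le3rt$.
\item[(ii)] For every $\gamma>0$, either $\P[\cB(\ell,4)]\ge1-98\gamma$, or there is $t$ with $e(t)\ge\gamma>e(2t)$.
\end{itemize}
\end{lemma}

\begin{proof}
In a $t$-cheap block, $\sum\min(z_x,t)<7kt/2$. Two adjacent $t$-cheap blocks are crossed lengthwise by $7k$ lines of the grid $2m\Z^2$. On one of them $\sum\min(z_x,t)<t$, and hence $\sum z_x<t$. In the same way, each $t$-cheap block has a row and a column with $\sum z_x<t$.

(i) Take one such line for each pair of consecutive blocks, and a row and a column in each block. Their union is a connected part of the grid that surrounds the inner box. Let $H$ be the union of optimal $m$-cycles at its points. By (T) and \eqref{eq:subadd}, $\kappa(H;\omega_U)\le3rt$. The interiors of these cycles cover the chosen lines and avoid the inner box, so $H$ contains a cycle surrounding that box. Apply Lemma~\ref{lem:cut}(i).

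(ii) If $e(1)\ge\gamma$, take the largest power $t$ of $2$ with $e(t)\ge\gamma$. Otherwise, with probability at least $1-98\gamma$, the central block and its right neighbour are $1$-cheap. They are then crossed by a line on which all weights vanish. The union $H$ of the optimal cycles along this line has diameter at least $\ell$, and $\kappa(H;\omega_{\Lambda_{4\ell}})=0$. By (R3), $\cB(\ell,4)$ occurs.
\end{proof}

We now allow the sprinkling to \emph{skip} a cell $x$, leaving it unchanged, if the current configuration has a body in $W_x$ with a cycle surrounding $x+\Lambda_{3m}$. The decision must be a function of the current states of the cells already visited. Inequality \eqref{eq:consume} remains valid.

\begin{lemma}\label{lem:martingale}
Sprinkle a finite set $D$ of cells at rate $\eta$, possibly with skips. Let the box $U$ contain their windows, and let $S$ be as in Section~\ref{sec:sprinkle}. For all $a,t>0$, with probability at least $1-e^{-a}$, one of the following holds:
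\begin{itemize}
\item[(a)] $\omega$ has a floppy set in $U$ of diameter at least $m/2$;
\item[(b)] $\omega'$ has a body in $U$ of diameter at least $\ell$;
\item[(c)] $\displaystyle\kappa(S;\omega_U)\ge\frac\eta2\sum_{x\in D}\min(z_x(\omega'),t)-at$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y_x=\min(z_x(G_x),t)$, which is at least $\min(z_x(\omega'),t)$. It is determined by $\omega$, $\hat\omega$ and the earlier variables $\xi$. Given these, the mean of $e^{-\xi_xy_x/t}$ is at most $e^{-\eta y_x/(2t)}$. By Markov's inequality, with probability at least $1-e^{-a}$,
\[
\sum_{x\in D}\xi_xy_x\ge\frac\eta2\sum_{x\in D}y_x-at.
\]
Suppose that (a) and (b) fail. Then every $\Gamma_x$ exists. If $x$ is skipped, Lemma~\ref{lem:cut}(i) gives $y_x=0$. In view of \eqref{eq:consume}, it remains to show that $\kappa(\Gamma_x;G_x)\ge y_x$ when $x$ is upgraded.

In that case $\kappa(\Gamma_x;\omega'_U)=0$. Consider a circuit of $G_x\cup K(\Gamma_x)$ that contains a pair of $\Gamma_x$. It is rigid, and every motion of $\omega'_U$ respects it. By (R3), its vertices lie in a body of $\omega'_U$. As (b) fails, the circuit lies in $W_x$. So a subset of $K(\Gamma_x)$ that is independent modulo the constraints of $G_x$ inside $W_x$ is also independent modulo all those of $G_x$. Hence $\kappa(\Gamma_x;G_x)=\kappa(\Gamma_x;(G_x)_{W_x})\ge z_x(G_x)$.
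\end{proof}

In both applications below, the size of $U$ is a fixed multiple of $m$. Since floppy sets are rare, the probability of (a) then tends to $0$ as $m\to\infty$.

\subsection{Rings at many consecutive scales}

\begin{lemma}\label{lem:many}
There are $i_0$ and $\rho_1>0$, depending only on $\rho$, such that for every $i\ge i_0$ we have $\P[\cR(\sigma_i)]\ge\rho_1$ once $m$ is large enough in terms of $i$.
\end{lemma}

\begin{proof}
We find $N$ and $c_3>0$, depending only on $\rho$, such that $\P[\cB(\ell,3N)]\ge c_3$ for every $J$ and all large $m$. Lemma~\ref{lem:ring} then gives the result, with $i_0$ such that $7^{i_0}\in[300N,3000N]$.

Let $\gamma$ be a small absolute constant. By Lemma~\ref{lem:cheap}(ii), we may assume that $e(t)\ge\gamma>e(2t)$ for some $t$. The $2t$-cheap blocks form a process with bounded range of dependence and density at least $1-49\gamma$. Consider the annulus of blocks with centres in $\Lambda_{2N\ell}\setminus\Lambda_{N\ell}$, with $N$ odd. By Peierls' argument, with probability tending to $1$ as $N\to\infty$, every $*$-connected path of blocks across it contains at least $N/2$ cheap blocks. By duality the annulus then contains $N/2$ disjoint cheap loops around the origin, and one of them has at most $C_2N$ blocks, with $C_2$ absolute.

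Let $U=\Lambda_{3N\ell}$, and let $S$ be the set of vertices of the $N^2$ central blocks that are pinned in $U$. When the loop exists, Lemma~\ref{lem:cheap}(i) gives
\begin{equation}\label{eq:upper}
\kappa(S;\omega_U)\le6C_2Nt.
\end{equation}

Put $K=112(6C_2+3)/\gamma$, and sprinkle the cells of the $N^2$ central blocks at rate $\eta=K/(Nk)$, without skips. For each of these blocks, consider the event $\cE_t$ attached to its cell centres. It depends on at most $25k^2$ cells. By \eqref{eq:change}, $\omega'$ satisfies it with probability at least $\gamma-5K/(N\sqrt\rho)$, which exceeds $\gamma/2$ for large $N$. By Chebyshev's inequality, with probability tending to $1$ as $N\to\infty$, at least $\gamma N^2/4$ of these events hold for $\omega'$. In that case the right-hand side of (c), with $a=2$, is at least
\[
\frac{K\gamma Nt}{112}-2t>6C_2Nt,
\]
so (c) is incompatible with \eqref{eq:upper}.

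Both limits in $N$ are uniform in $m$, $J$ and $t$. We fix $N$ large in terms of $\rho$, and then take $m$ large. Lemma~\ref{lem:martingale} shows that (b) has probability at least $1/2$. By \eqref{eq:change}, $\P[\cB(\ell,3N)]\ge\frac14e^{-K^2/\rho}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:frequent}}

Fix $\varepsilon\in(0,1)$. Set $\gamma=\varepsilon/5000$, define $a$ by $e^{-a}=\gamma\varepsilon/8$, and put $K=28(289+a)$. Choose $J>i_0$ so large that $k\ge K$ and
\begin{equation}\label{eq:J}
\frac{K^2}\rho\Big(1-\frac{\rho_1}{49}\Big)^{J-i_0}\le\Big(\frac{\gamma\varepsilon}8\Big)^2.
\end{equation}
We show that $\P[\cB(\ell,9)]\ge1-\varepsilon$ for large $m$. Suppose that this fails. By Lemma~\ref{lem:cheap}(ii), there is then $t$ with $e(t)\ge\gamma>e(2t)$.

Let $D$ be the set of cell centres of the central block. Let $\cG$ be the event that $\cE_t(D)$ occurs, that $\cB(\ell,9)$ fails, and that the $48$ blocks with centres on $\partial\Lambda_{6\ell}$ are $2t$-cheap. The first two conditions are decreasing, and the first is independent of the third. Hence
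\begin{equation}\label{eq:G}
\P[\cG]\ge e(t)\big(\varepsilon-48\cdot49\,\gamma\big)\ge\gamma\varepsilon/2.
\end{equation}

We sprinkle $D$ at rate $\eta=K/k$ in the following order. Divide the block recursively, each square of side $\sigma_{i+1}$ having $49$ children of side $\sigma_i$. Treat the children of a square one after another, the central one last. On reaching a central child of side $\sigma_i$ and centre $y$, skip all its cells if the current configuration satisfies $y+\cR(\sigma_i)$. This event depends only on the other children, which have been treated already. Its ring lies in the block and surrounds $x+\Lambda_{3m}$ for each skipped cell $x$. So these skips are allowed.

Given the final states of the earlier cells, a skipped cell has its original law, and any other cell has relative entropy at most $\eta^2/\rho$. A cell is skipped in particular if $\omega$ satisfies the ring event for one of the central children containing it. These events involve disjoint annuli, so they are independent. By Lemma~\ref{lem:many}, those with $i_0\le i<J$ have probability at least $\rho_1$. For a uniformly chosen cell, the squares containing it are central independently, each with probability $1/49$. So the expected number of cells that are not skipped is at most $k^2(1-\rho_1/49)^{J-i_0}$.

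By the chain rule, the relative entropy of the law of $\omega'$ with respect to $\P$ is at most the left-hand side of \eqref{eq:J}. Pinsker's inequality and \eqref{eq:G} give
\begin{equation}\label{eq:Gprime}
\P[\omega'\in\cG]\ge3\gamma\varepsilon/8.
\end{equation}

Now apply Lemma~\ref{lem:martingale} with $U=\Lambda_{9\ell}$, and suppose that $\omega'\in\cG$. Then (b) fails. The $48$ blocks are $2t$-cheap for $\omega$ as well, since their windows avoid the central block. Lemma~\ref{lem:cheap}(i) gives $\kappa(S;\omega_U)\le288t$, whereas the right-hand side of (c) is at least $Kt/28-at=289t$. So (c) fails too. Therefore $\P[\omega'\in\cG]\le\gamma\varepsilon/8+o(1)$ as $m\to\infty$, which contradicts \eqref{eq:Gprime}.\qed

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
If $p>p_r$, then $\theta^1(p)\ge\theta^0(p)>0$.

Suppose that $\theta^1(p)>0$, so that $p>0$. Floppy sets are rare by Lemma~\ref{lem:floppy}. Bodies are then not rare, by Proposition~\ref{prop:rare}. Proposition~\ref{prop:frequent} and Lemma~\ref{lem:ring} give $\sup_n\P_p[\cR(n)]=1$.

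Finally, suppose that $\P_p[\cR(n)]>1-\varepsilon_0$ for some $n$, where $\varepsilon_0$ is a small absolute constant. The event depends on finitely many edges, so the same inequality holds at some $p'<p$. The points $x\in2n\Z^2$ at which $x+\cR(n)$ occurs form a process with bounded range of dependence. By \cite{LSS}, at both $p$ and $p'$ it almost surely has an infinite cluster that surrounds every box. By (T) and (R1), the corresponding rings have a rigid union. Thus, almost surely,
\begin{equation}\label{eq:infinite}
\text{$\omega$ has an infinite rigid subgraph with a cycle around every box.}
\end{equation}
Hence $\theta^0(p')>0$, and $p>p'\ge p_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:criterion}, $\theta^0(p)=\theta^1(p)=0$ for all $p\le p_r$.

Let $p>p_r$, and let $H$ be as in \eqref{eq:infinite}. Take a body $B\subset H$ with a cycle around the origin, and a box $U\supset B$. Suppose that the origin is pinned in every box. As in Lemma~\ref{lem:cut}(i), a motion of $\omega_U$ that vanishes on $B$ also vanishes at the origin. By (R3), some body $B'$ contains the origin and all vertices of $B$. Then $H\cup B'$ is rigid, and so $\theta^0(p)=\theta^1(p)$.

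The function $\theta^1$ is non-decreasing and is a decreasing limit of polynomials. It is therefore right-continuous. For left-continuity at $p>p_r$, use the standard monotone coupling and take $H$ at some parameter in $(p_r,p)$. If the origin is pinned in every box at $p$, construct $B'$ as above. Being finite, $B'$ is almost surely open at some parameter below $p$. Thus $\lim_{p'\uparrow p}\theta^0(p')\ge\theta^1(p)$.
\end{proof}

\begin{remark}\label{rem:bc}
For every $p$, free and wired boundary conditions almost surely make the same pairs of vertices mutually rigid. Indeed, suppose that for every $n$, the vertices $u$ and $v$ lie in a common body once all edges outside $\Lambda_n$ are opened. If they do not lie in a common body of $\omega$, then each of these bodies uses an edge outside $\Lambda_n$, so $u$ and $v$ are pinned in every box. This is impossible for $p\le p_r$. For $p>p_r$, the preceding proof attaches both vertices to $H$, and they lie in a common body after all.
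\end{remark}

\end{document}
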